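\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\RGc}{R\Gamma_{c}}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GSO}{GSO}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\title{Borel stability for Igusa varieties}
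\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G35 (primary), 11G18, 14F20}

\begin{document}

\begin{abstract}
We prove that the $\ell$-adic cohomology of the Igusa tower over the moduli space of ordinary abelian varieties of dimension $g$ is independent of the level in degrees less than $g/2$, and is rationally zero in the positive degrees of this range. A similar theorem holds for every Newton polygon without slope $1/2$. Both are deduced from a local theorem about sheaves on the stack of symplectic bundles on the Fargues--Fontaine curve.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

Borel \cite{Borel} showed that all congruence subgroups of $\Sp_{2g}(\Z)$ have the same rational cohomology in degrees that are small compared to $g$. Geometrically, adding level structure does not change the low-degree rational cohomology of the complex moduli space of principally polarized abelian varieties. In characteristic $p$, level structure at $p$ takes a different form. Fix distinct primes $p$ and $\ell$ and an integer $N\geq 3$ prime to $p$. Let $\mathcal{A}_{g,N}$ be the moduli space over $k=\overline{\F}_{p}$ of principally polarized abelian varieties of dimension $g$ with level $N$ structure.

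\begin{definition*}
The \emph{Igusa variety} $\Ig_{m}$ is the finite \'etale cover of the ordinary locus of $\mathcal{A}_{g,N}$ which classifies embeddings of $\mu_{p^{m}}^{g}$ into the abelian variety. In particular $\Ig_{0}$ is the ordinary locus itself.
\end{definition*}

In degree zero, the analogue of Borel's theorem is classical.

\begin{theorem*}[Irreducibility of the Igusa tower \cite{Igusa,FC}]
The map $\Ig_{m}\to\mathcal{A}_{g,N}$ induces a bijection on connected components.
\end{theorem*}

We will extend this to higher degrees (Theorem \ref{theorem:Borel}).

\begin{theorem*}[Borel stability for the Igusa tower]
Let $g\geq 2$ and $i<g/2$. Then
$$H^{i}(\Ig_{1},\Z/\ell^{n})\to H^{i}(\Ig_{m},\Z/\ell^{n})$$
is an isomorphism for all $m,n\geq 1$. If $i>0$, then $H^{i}(\Ig_{m},\Q_{\ell})=0$ for all $m\geq 0$.
\end{theorem*}

The range does not depend on $p$, $\ell$, $N$ or $m$. For example, when $g\geq 3$ the first Betti number is zero at every level, whereas for Igusa curves it is unbounded.

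There are Igusa varieties for the other Newton polygons as well.

\begin{definition*}
Let $\XX$ be a principally polarized $p$-divisible group of dimension $g$ over $k$. Its \emph{central leaf} is the locus in $\mathcal{A}_{g,N}$ where the $p$-divisible group is isomorphic to $\XX$. Here isomorphisms respect polarizations up to a multiplier in $\Z_{p}^{\times}$. For an open subgroup $K\subset\Aut(\XX)$, the \emph{Igusa variety} $\Ig_{\XX,K}$ is the finite \'etale cover of the leaf whose geometric points are such isomorphisms modulo $K$. If $\XX$ has slopes $\lambda_{1},\ldots,\lambda_{2g}$, we put
$$\delta(\XX)=\sum_{j=1}^{2g}\left|\lambda_{j}-\tfrac12\right|.$$
\end{definition*}

The integer $\delta(\XX)$ is $0$ in the supersingular case and $g$ in the ordinary case. The general form of our result is the following.

\begin{theorem*}[Borel stability for Igusa varieties]
Suppose that $g\geq 2$ and that $1/2$ is not a slope of $\XX$. Then $H^{i}(\Ig_{\XX,K},\Q_{\ell})=0$ for all $K$ and all $0<i<\delta(\XX)/2$. In particular this holds for the central leaf. If $K$ is pro-$p$ and $i<\delta(\XX)/2$, then $H^{i}(\Ig_{\XX,K},\Z/\ell^{n})$ depends on $K$ only through its group of multipliers.
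\end{theorem*}

The problem of computing the $\ell$-adic cohomology of Igusa varieties is discussed by Kret and Shin \cite[\S 1]{KS}. It is solved in degree zero, by Chai and Oort \cite{CO} in the Siegel case, and by Kret and Shin for Shimura varieties of Hodge type (see also van Hoften and Xiao \cite{vHX}). Shin's trace formula \cite{Shin} applies to the alternating sum of the cohomology groups, but does not separate the degrees. Individual degrees have been studied by Boyer \cite{Boyer} for the unitary Shimura varieties of Harris and Taylor, and by Caraiani and Scholze \cite{CS,CS2} after localizing at a generic system of Hecke eigenvalues. Affineness and Artin vanishing give bounds above the middle degree \cite{CS2,HL}. We know of no earlier vanishing theorem for the whole of $H^{i}(\Ig_{m},\Q_{\ell})$ in a range of low positive degrees.

Charney \cite{Charney} and Cohen \cite{Cohen} gave algebraic proofs of versions of Borel's theorem, in which independence of the level is deduced from the triviality of a group action on homology. We also argue through the triviality of an action. The cohomology of an Igusa variety is a stalk of a complex on the stack $\Bun_{G}$ of Fargues and Scholze \cite{FS}, where $G=\GSp_{2g}$. We prove the following local statement as Theorem \ref{theorem:local}. The notation is explained in \S\S\ref{section:cohom} and \ref{section:spec}.

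\begin{theorem*}
Let $g\geq 2$, and let $\FF$ be a complex of $\Z/\ell^{n}$-modules on $\Bun_{G}$ in perverse degrees $\geq 0$. Let $b$ be the point attached to a group $\XX$ without slope $1/2$, and let $K\subset J_{b}$ be an open pro-$p$ subgroup. If $\gamma\in J_{b}$ has multiplier $1$ and normalizes $K$, then $(\gamma-1)^{2^{i+1}}$ kills $H^{i}(\FF_{b})^{K}$ for $i<\delta(\XX)/2$.
\end{theorem*}

Taking $\gamma$ in a pro-$p$ group gives independence of the level. Taking $\gamma$ to be a power of Frobenius gives the vanishing, by Deligne's theory of weights. No automorphic forms or trace formulas are needed.

The main step concerns the space of Lagrangian subbundles of the semistable symplectic bundle $\OO(1/2)^{g}$. This space is defined by quadratic equations, and we study it by the circle method. A sheaf-theoretic circle method for varieties was developed by Browning and Sawin \cite{BS}, and the Fourier kernel that we use is that of Ansch\"utz and Le Bras \cite{ALB}. Our argument does not cover Newton polygons in which $1/2$ is a slope, because the relevant subbundles are then not Lagrangian. We do not claim that the range $\delta(\XX)/2$ is optimal.

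\subsection*{Outline}
\S\ref{section:cohom} collects the facts we need about cohomology with compact support and about $\Bun_{G}$. \S\ref{section:spec} gives a general criterion for a group element to act unipotently on a stalk. \S\ref{section:iso} verifies the criterion by studying isotropic subbundles. \S\ref{section:Borel} applies the result to Igusa varieties.

\section{Cohomology with compact support}
\label{section:cohom}

We use the \'etale cohomology of diamonds \cite{Scholze}, with coefficients $\Lambda=\Z/\ell^{n}$ or $\overline{\F}_{\ell}$. Fix an algebraically closed perfectoid field $C\supset k$. A \emph{space} is a locally spatial diamond which is partially proper and of finite transcendence dimension over $C$. The direct images that we consider are overconvergent, so their stalks may be computed at geometric points of rank one. We enlarge $C$ without comment when we do so.

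\begin{definition*}
For a space $S$, we write $\dim S\leq m$ if $H^{i}_{c}(S,\mathcal{G})=0$ for all $i>2m$ and all \'etale sheaves $\mathcal{G}$ of $\Lambda$-modules.
\end{definition*}

By duality, this holds if $S$ is cohomologically smooth of dimension $m$. It passes to locally closed subspaces of $S$ and to torsors over $S$ under locally profinite groups, since in both cases direct image with compact support is exact.

If $J$ is a perfect group, then the $\Lambda[J]$-modules with trivial action are closed under subquotients and extensions. So triviality of the action can be followed through spectral sequences in the same way as vanishing. Base change, excision and the Leray spectral sequence now give the following.

\begin{lemma}
\label{lemma:fibres}
Let $T\to S$ be a map of spaces and $\LL$ a local system on $T$. Suppose that $S$ has a finite stratification by subspaces $S_{a}$ with $\dim S_{a}\leq m_{a}$, and that $H^{i}_{c}(T_{s},\LL)=0$ for $i>n_{a}$ at all geometric points $s$ of $S_{a}$. Then $H^{i}_{c}(T,\LL)=0$ for $i>\max_{a}(n_{a}+2m_{a})$. If a perfect group $J$ acts on $(T,\LL)$ over $S$, the same holds with ``is zero'' replaced by ``has trivial $J$-action''.
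\end{lemma}

\subsection*{Bundles}
A \emph{bundle} is a vector bundle on the Fargues--Fontaine curve for $\Q_{p}$. Over $C$, every bundle is a direct sum of stable bundles $\OO(\lambda)$ with $\lambda\in\Q$. Let $\deg^{+}F$ be the degree of the part of $F$ with positive slopes, which is the largest degree of a subsheaf of $F$. Put
$$\deg^{-}F=\deg^{+}F^{\vee}=\deg^{+}F-\deg F,\qquad d(F)=\deg^{\pm}(F^{\vee}\otimes F).$$

We write $\HH^{0}(F)$ for the Banach--Colmez space of sections of $F$. If $F$ has positive slopes, we write $\HH^{1}(F^{\vee})$ for the space of extensions of $F$ by $\OO$. In that case both spaces are connected and cohomologically smooth of dimension $\deg F$, and both have $\RGc=\Lambda[-2\deg F]$ \cite[II.3.5, V.2.1]{FS}. For general $F$, the space $\HH^{0}(F)$ is the product of a space of this kind with a finite-dimensional $\Q_{p}$-vector space, so $\dim\HH^{0}(F)\leq\deg^{+}F$. The quotient $\mathbb{P}(F)=(\HH^{0}(F)\setminus 0)/\Q_{p}^{\times}$ is proper \cite[II.3.5]{FS}.

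\subsection*{Charts}
Let $G$ be a connected reductive group over $\Q_{p}$. The points of $\Bun_{G}$ are the classes $b$ in Kottwitz's set $B(G)$. We write $i_{b}$ for the inclusion of the corresponding stratum, $\nu_{b}$ for the Newton point, $J_{b}$ for the $p$-adic group of automorphisms of the isocrystal, and $d_{b}=\langle 2\rho,\nu_{b}\rangle$. For $G=\GL_{h}$ and a bundle $F$, this number is $d(F)$. We write $b'\leq b$ if $b'$ is a generization of $b$. There are finitely many such $b'$. We need the following results of \cite[III.5, V.2--V.4]{FS}.

\begin{itemize}
\item The stratum of $b$ is the classifying stack of a group $U_{b}\rtimes J_{b}$, where $U_{b}$ is an iterated extension of spaces $\HH^{0}(F)$ with $F$ of positive slopes, of total dimension $d_{b}$. Complexes on the stratum are complexes of smooth representations of $J_{b}$. We write $\FF_{b}=i_{b}^{*}\FF$.
\item Let $\tM_{b}$ be the space of $G$-bundles with a filtration whose graded pieces are identified with the isoclinic summands of the bundle of $b$, the smallest slopes occurring as subobjects. It is an iterated torsor under spaces $\HH^{1}(F^{\vee})$, of total dimension $d_{b}$. The map $[\tM_{b}/J_{b}]\to\Bun_{G}$ is representable, partially proper and cohomologically smooth of dimension $d_{b}$ \cite[V.3.5, V.3.7]{FS}.
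\item The cohomology of $\tM_{b}$ with coefficients in any complex defined over $k$ is the stalk at the split bundle. In particular, for $\FF$ on $\Bun_{G}$ and an open pro-$p$ subgroup $K\subset J_{b}$, we have $R\Gamma([\tM_{b}/K],\FF)=\FF_{b}^{K}$ \cite[V.4.2]{FS}.
\end{itemize}

A complex $\FF$ is \emph{in perverse degrees $\geq 0$} if $i_{b}^{!}\FF$ lies in degrees $\geq d_{b}$ for all $b$.

\subsection*{The spectral sequence}
Let $T\to S$ be a torsor under a $p$-adic reductive group $\Gamma$, and let $\mathcal{G}$ be a sheaf on $S$. Then $\RGc(S,\mathcal{G})$ is the complex of derived coinvariants of the smooth action of $\Gamma$ on $\RGc(T,\mathcal{G})$. One sees this by resolving the trivial representation by sums of representations compactly induced from open pro-$p$ subgroups. Thus there is a spectral sequence
\begin{equation}
\label{eq:HS}
H_{s}(\Gamma,H^{j}_{c}(T,\mathcal{G}))\Rightarrow H^{j-s}_{c}(S,\mathcal{G}),
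\end{equation}
which is natural for automorphisms commuting with $\Gamma$.

\begin{lemma}
\label{lemma:torsor}
Let $T\to S$ be a torsor under $U_{b}\rtimes J_{b}$. If $H^{i}_{c}(T,\mathcal{G})=0$ for $i>m$, then $H^{i}_{c}(S,\mathcal{G})=0$ for $i>m-2d_{b}$. The same holds for triviality of the action of a perfect group which acts on $(T,S,\mathcal{G})$ and commutes with $U_{b}\rtimes J_{b}$.
\end{lemma}

\begin{proof}
The connected group $U_{b}$ acts trivially on $\RGc(U_{b},\Lambda)=\Lambda[-2d_{b}]$. Hence $\RGc(T,\mathcal{G})=\RGc(T/U_{b},\mathcal{G})[-2d_{b}]$. Now apply \eqref{eq:HS} to $T/U_{b}\to S$.
\end{proof}

\begin{lemma}
\label{lemma:strata}
The locus $\tM_{b}^{b'}\subset\tM_{b}$ where the bundle has type $b'$ satisfies $\dim\tM_{b}^{b'}\leq d_{b}-d_{b'}$.
\end{lemma}

\begin{proof}
Let $T$ be the fibre of $\tM_{b}\to\Bun_{G}$ over a $C$-point of type $b'$. Then $T/J_{b}$ is cohomologically smooth of dimension $d_{b}$, so $\dim T\leq d_{b}$. Since $T\to\tM_{b}^{b'}$ is a torsor under $U_{b'}\rtimes J_{b'}$, Lemma \ref{lemma:torsor} applies.
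\end{proof}

\section{Spectral sequences}
\label{section:spec}

From now on $G=\GSp_{2g}$. We work on the component of $\Bun_{G}$ where the symplectic form takes values in a line bundle of degree $1$. Its semistable, or \emph{basic}, point is
$$E=\OO(1/2)^{g},\qquad \psi:\wedge^{2}E\to\OO(1),$$
where $\psi$ is the orthogonal sum of the determinant forms on the summands. Let $\tilde{J}$ be the group of similitudes of $(E,\psi)$, and let $J$ be the group of isometries. The multiplier $\tilde{J}\to\Q_{p}^{\times}$ is surjective, because the reduced norm of the quaternion algebra $\operatorname{End}\OO(1/2)$ is surjective. The group $J$ consists of the $\Q_{p}$-points of an inner form of $\Sp_{2g}$. For $g\geq 2$ this form is isotropic, so $J$ is perfect \cite[\S 7.2]{PR}.

Let $b$ be a point of this component, and let $J_{b}^{1}\subset J_{b}$ be the kernel of the multiplier. The universal bundle on $\tM_{b}$ has a symplectic form with values in $\OO(1)$.

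\begin{definition*}
Let $Y_{b}$ be the space of points of $\tM_{b}$ together with an isometry from the underlying bundle to $E$.
\end{definition*}

Thus $Y_{b}$ is a $J$-torsor over the semistable locus $\tM_{b}^{ss}$, and it carries a commuting action of $J_{b}^{1}$. For $T=Y_{b}$, $\tM_{b}^{ss}$ or $\tM_{b}$, we write
$$H_{t}(T)=H_{c}^{2d_{b}-t}(T,\Lambda).$$
These groups vanish for $t<0$. Take $\Lambda=\Z/\ell^{n}$, let $\FF$ be a complex on $\Bun_{G}$, and let $r$ be a positive integer.

\begin{theorem}
\label{theorem:spec}
Assume:
\begin{enumerate}
\item $i_{b'}^{!}\FF$ lies in degrees $\geq d_{b'}$ for all $b'\leq b$;
\item $d_{b'}\geq r$ for all non-basic $b'\leq b$;
\item $J$ acts trivially on $H_{t}(Y_{b})$ for $t<r$.
\end{enumerate}
Let $K\subset J_{b}$ be an open pro-$p$ subgroup, and let $\gamma\in J_{b}^{1}$ normalize $K$. Then $(\gamma-1)^{2^{i+1}}$ kills $H^{i}(\FF_{b})^{K}$ for $i<r$.
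\end{theorem}

It will be important that the exponent does not depend on $n$.

\begin{proof}
We first study the action of $\gamma$ on $H_{t}(Y_{b})$, and then pass to the stalk.

\smallskip
\noindent\emph{The action on $H_{t}(Y_{b})$.}
We have $H_{0}(\tM_{b})=\Lambda$ and $H_{t}(\tM_{b})=0$ for $t\neq 0$. Let $\theta\in\Lambda^{\times}$ be the scalar by which $\gamma$ acts on $H_{0}(\tM_{b})$. By assumption (2) and Lemma \ref{lemma:strata}, the complement of $\tM_{b}^{ss}$ has dimension at most $d_{b}-r$. Hence $H_{t}(\tM_{b}^{ss})=H_{t}(\tM_{b})$ for $t<2r-1$, and in particular for $t<r$. The spectral sequence \eqref{eq:HS} reads
$$E^{2}_{st}=H_{s}(J,H_{t}(Y_{b}))\Rightarrow H_{s+t}(\tM_{b}^{ss}).$$
By assumption (3), $E^{2}_{0t}=H_{t}(Y_{b})$ for $t<r$. So $H_{0}(Y_{b})=\Lambda$, with $\gamma$ acting by $\theta$. For $0<t<r$ we have $E^{\infty}_{0t}=0$. The images of the differentials therefore filter $H_{t}(Y_{b})$, with graded pieces that are subquotients of the groups $H_{t-t'+1}(J,H_{t'}(Y_{b}))$ for $0\leq t'<t$. By induction,
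\begin{equation}
\label{eq:unip}
(\gamma-\theta)^{2^{t}}H_{t}(Y_{b})=0\qquad(t<r).
\end{equation}

\smallskip
\noindent\emph{Removing the scalar.}
Consider the cohomologically smooth map $f:[\tM_{b}/K]\to\Bun_{G}$, and let $j$ be the open immersion of the basic stratum. Put
$$D=j^{*}Rf_{!}Rf^{!}\Lambda.$$
This is a complex of smooth representations of $\tilde{J}$ in degrees $\leq 0$. The element $\gamma$ acts on $[\tM_{b}/K]$ over $\Bun_{G}$, and so acts on $D$.

The invertible complex $Rf^{!}\Lambda$ is pulled back from $[\tM_{b}/J_{b}]$. It becomes constant on the connected space $\tM_{b}$, since a generator of its stalk at the split bundle extends to a global section. So it is $\Lambda[2d_{b}]$ twisted by a character $\epsilon$ of $J_{b}$. The fibre of $\tM_{b}\to\Bun_{G}$ over $E$ is $\tilde{J}\times^{J}Y_{b}$. A continuous section of the multiplier identifies this with $\Q_{p}^{\times}\times Y_{b}$, where $J_{b}^{1}$ acts on the second factor only. By base change,
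$$H^{-t}(D)=\big(C_{c}^{\infty}(\Q_{p}^{\times},\Lambda)\otimes H_{t}(Y_{b})\otimes\epsilon\big)^{K}.$$
In particular $\gamma$ acts on $H^{0}(D)$ by $\theta\epsilon(\gamma)$. The trace $H^{0}(D)\to\Lambda$ is $\gamma$-invariant, and it is surjective because $Y_{b}$ is nonempty. Thus $\theta\epsilon(\gamma)=1$. By \eqref{eq:unip}, $(\gamma-1)^{2^{t}}$ kills $H^{-t}(D)$ for $t<r$.

\smallskip
\noindent\emph{The action on the stalk.}
We may restrict $\FF$ to the open substack of points $b'\leq b$. The fibre of $\FF\to Rj_{*}j^{*}\FF$ is then a finite iterated extension of the complexes $Ri_{b'*}i_{b'}^{!}\FF$ with $b'$ non-basic. By assumptions (1) and (2), it lies in degrees $\geq r$. So for $i<r$ we have a $\gamma$-equivariant injection
$$H^{i}(\FF_{b})^{K}\hookrightarrow H^{i}([\tM_{b}/K],f^{*}Rj_{*}j^{*}\FF)=\Ext^{i}_{\tilde{J}}(D,j^{*}\FF).$$
The equality holds because $Rf_{!}(Rf^{!}\Lambda\otimes-)$ is left adjoint to $f^{*}$. By assumption (1), $j^{*}\FF$ lies in degrees $\geq 0$. Hence the group on the right is filtered by subquotients of $\Ext^{i-t}_{\tilde{J}}(H^{-t}(D),j^{*}\FF)$ for $0\leq t\leq i$. Since $\gamma$ acts through $D$ and $\sum_{t\leq i}2^{t}<2^{i+1}$, the theorem follows.
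\end{proof}

\section{Isotropic subbundles}
\label{section:iso}

We now show that Theorem \ref{theorem:spec} applies when $1/2$ is not a slope of $b$. We begin with the spaces that will occur as fibres of $Y_{b}$.

\begin{definition*}
Let $A$ be a bundle of rank $h\leq g$ with slopes $\leq 1/2$. Let $\oY(A)$ be the space of maps $\phi:A\to E$ with $\phi^{*}\psi=0$. Let $Y(A)\subset\oY(A)$ be the open subspace where $\phi$ is an isomorphism onto a subbundle. Put
$$\delta(A)=h-2\deg A,\qquad m(A)=(2g-h+1)\delta(A)+2d(A).$$
\end{definition*}

The group $J$ acts on both spaces. The space $\oY(A)$ is a variant of the Drinfeld compactification, which was studied on the Fargues--Fontaine curve by Hamann \cite{Hamann}.

To detect the equation $\phi^{*}\psi=0$ we use the Fourier kernel of \cite{ALB}. Take $\Lambda=\overline{\F}_{\ell}$ and fix a nontrivial smooth character $\chi:\Q_{p}\to\Lambda^{\times}$.

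\begin{definition*}
Let $F$ have positive slopes. Given $s\in\HH^{0}(F)$ and an extension $0\to\OO\to F_{\xi}\to F\to 0$ with class $\xi$, the lifts of $s$ to $F_{\xi}$ form a $\Q_{p}$-torsor. Pushing out along $\chi$ gives a local system $\LL(s,\xi)$ of rank one on $\HH^{0}(F)\times\HH^{1}(F^{\vee})$.
\end{definition*}

This local system is multiplicative in each variable. For a map $u:F\to F'$ we have $\LL(us,\xi')=\LL(s,u^{\vee}\xi')$. We recall the orthogonality relations, with a proof.

\begin{lemma}
\label{lemma:orth}
A multiplicative local system of rank one on a connected commutative group space is either constant or has $\RGc=0$. Moreover $\RGc(\HH^{0}(F),\LL(-,\xi))=0$ for $\xi\neq 0$, and $\RGc(\HH^{1}(F^{\vee}),\LL(s,-))=0$ for $s\neq 0$.
\end{lemma}

\begin{proof}
Let $\LL$ be multiplicative on $P$, and put $S=\RGc(P,\LL)$. The substitution $(x,y)\mapsto(x+y,y)$ shows that $S\otimes\LL$ is isomorphic to the constant complex $S$ on $P$. If $S\neq 0$, then $\LL$ is a summand of a constant sheaf, and so is constant.

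A $\Q_{p}$-torsor with connected total space gives a nonconstant local system. So it remains to see that the two torsors are connected. The first is $\HH^{0}(F_{\xi})$. The slopes of $F_{\xi}$ are $\geq 0$, and a nonzero map $F_{\xi}\to\OO$ would split the extension, so they are positive. The second is the space of extensions of $F/s\OO$ by $\OO$. The sheaf $F/s\OO$ is the direct sum of a bundle $F'$ with positive slopes and torsion sheaves $\OO/\OO(-Z)$. So this space is the product of $\HH^{1}(F'^{\vee})$ and the spaces $\HH^{0}(\OO(Z))/\Q_{p}$, all of which are connected.
\end{proof}

We can now prove the local theorem. For a point $b$, let $A_{b}$ be the sum of the summands of slope $<1/2$ in its bundle, and put $\delta(b)=\delta(A_{b})$. This is the sum of $|\lambda-1/2|$ over the $2g$ slopes $\lambda$ of $b$.

\begin{theorem}
\label{theorem:local}
Let $g\geq 2$, and suppose that the slopes of $b$ lie in $[0,1]$ and are different from $1/2$. Let $\FF$ be a complex of $\Z/\ell^{n}$-modules on $\Bun_{G}$ such that $i_{b'}^{!}\FF$ lies in degrees $\geq d_{b'}$ for all $b'\leq b$. Let $K\subset J_{b}$ be an open pro-$p$ subgroup, and let $\gamma\in J_{b}^{1}$ normalize $K$. Then $(\gamma-1)^{2^{i+1}}$ kills $H^{i}(\FF_{b})^{K}$ for $i<\delta(b)/2$.
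\end{theorem}

\begin{proof}
We apply Theorem \ref{theorem:spec} with $r=\lceil\delta(b)/2\rceil$. Since $\delta(b)\leq g$, we have $r\leq(g+1)/2$. Assumption 1 is part of the hypothesis, so two assumptions remain.

\medskip
\noindent\textbf{Assumption 2.} \emph{Every non-basic $b'$ has $d_{b'}\geq(g+1)/2$.}

\smallskip
Write the slopes of $b'$ as $1/2\pm\nu_{j}$ with $\nu_{1}\geq\cdots\geq\nu_{g}\geq 0$. By Chebyshev's sum inequality,
$$d_{b'}=\sum_{j}2(g+1-j)\nu_{j}\geq(g+1)\sum_{j}\nu_{j}=\frac{g+1}{2}\,\delta(b'),$$
and $\delta(b')$ is a positive integer.

\medskip
\noindent\textbf{Assumption 3.} \emph{The group $J$ acts trivially on $H^{i}_{c}(Y_{b},\Z/\ell^{n})$ for $i>2d_{b}-\delta(b)/2$.}

\smallskip
Since $J$ is perfect, it suffices to prove this for $\F_{\ell}$, and hence for $\Lambda=\overline{\F}_{\ell}$. We use these coefficients for the rest of the proof. We treat $\oY(A)$, then $Y(A)$, and then $Y_{b}$. In the next two lemmas the vanishing statements are proved for all $g\geq 1$, and the statements about $J$ for $g\geq 2$.

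\begin{lemma}
\label{lemma:circle}
Let $A$ have rank $h$, with $1\leq h\leq g$, and slopes $<1/2$. Then $H^{i}_{c}(\oY(A))=0$ for $i>m(A)$, and $J$ acts trivially on $H^{i}_{c}(\oY(A))$ for $i>m(A)-\delta(A)$.
\end{lemma}

\begin{proof}
Write $\delta=\delta(A)$. The bundles $A^{\vee}\otimes E$ and $F=(\wedge^{2}A^{\vee})(1)$ have positive slopes. Their degrees are $g\delta$ and $e=(h-1)\delta/2$. Put $P=\HH^{0}(A^{\vee}\otimes E)$ and $\Xi=\HH^{1}(F^{\vee})$. Then $\oY(A)$ is the zero locus of the $J$-invariant quadratic map
$$Q:P\to\HH^{0}(F),\qquad Q(\phi)=\phi^{*}\psi.$$
Integrating over $\Xi$ and using Lemma \ref{lemma:orth}, we get a $J$-equivariant isomorphism
\begin{equation}
\label{eq:circle}
\RGc(\oY(A))=\RGc\big(P\times\Xi,\LL(Q(\phi),\xi)\big)[2e].
\end{equation}
We will integrate over $P$ first. For a geometric point $\xi$ of $\Xi$, put
$$S_{\xi}=\RGc\big(P,\LL(Q(-),\xi)\big).$$
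This is a quadratic Gauss sum, analogous to a stalk of the theta-sheaf of Lysenko \cite{Lysenko}.

\smallskip
\noindent\emph{The strata of $\Xi$.}
Embed $\wedge^{2}A$ in $A\otimes A$ by $a\wedge a'\mapsto a\otimes a'-a'\otimes a$. Then $F^{\vee}=(\wedge^{2}A)(-1)$ is the unipotent radical of the stabilizer of $A$ in the orthogonal group of $A\oplus A^{\vee}(1)$. So $\xi$ defines an extension
$$0\to A\to V_{\xi}\to A^{\vee}(1)\to 0$$
in which $V_{\xi}$ is a $\GSO_{2h}$-bundle, with a symmetric form valued in $\OO(1)$. Stratify $\Xi$ by the type $v$ of this bundle. Write the slopes of $v$ as $1/2\pm\nu_{j}$ with $\nu_{1}\geq\cdots\geq\nu_{h}\geq 0$. Let $u$ be the number of nonzero $\nu_{j}$, and put $\delta_{v}=2\sum\nu_{j}$. Then $\delta_{v}$ is the largest value of $2\deg-\rk$ on a subsheaf of $V_{\xi}$. The corresponding maxima for $A$ and $A^{\vee}(1)$ are $0$ and $\delta$. Together with Chebyshev's inequality, this gives
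\begin{equation}
\label{eq:dv}
\delta_{v}\leq\delta,\qquad 2d_{v}=2\sum_{j\leq u}2(h-j)\nu_{j}\geq(2h-u-1)\delta_{v}.
\end{equation}
Let $v_{0}$ be the type of $A\oplus A^{\vee}(1)$, so that $d_{v_{0}}=e+d(A)$. The space $\Xi$ is the closed subspace of the chart $\tM_{v_{0}}$ on which the filtration of the part of slope $<1/2$ is split. By Lemma \ref{lemma:strata}, the stratum $\Xi^{v}$ satisfies
\begin{equation}
\label{eq:Xi}
\dim\Xi^{v}\leq e+d(A)-d_{v}.
\end{equation}

\smallskip
\noindent\emph{Weyl differencing.}
Write $Q(\phi+\eta)=Q(\phi)+Q(\eta)+B(\phi,\eta)$, where
$$B(\phi,\eta)(a\wedge a')=\psi(\phi a,\eta a')-\psi(\phi a',\eta a).$$
For fixed $\eta$, the map $B(-,\eta)$ comes from a map of bundles $A^{\vee}\otimes E\to F$. Its transpose sends $\xi$ to a class $\eta\cdot\xi\in\Ext^{1}(E,A)$, and
$$\LL(B(\phi,\eta),\xi)=\LL(\phi,\eta\cdot\xi).$$
By the formula for $B$, the class $\eta\cdot\xi$ is, up to sign, the pullback of the extension $V_{\xi}$ along the adjoint $\eta^{\dagger}:E\to A^{\vee}(1)$. So $\eta\cdot\xi=0$ exactly when $\eta^{\dagger}$ lifts to $V_{\xi}$. A lift is unique, because $\Hom(E,A)=0$. Hence
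$$R=\{\eta\in P:\eta\cdot\xi=0\}\cong\HH^{0}(E^{\vee}\otimes V_{\xi}),\qquad\dim R\leq g\delta_{v}.$$
A similitude of $E$ with multiplier $-1$ gives an isomorphism $S_{-\xi}\cong S_{\xi}$. By the K\"unneth formula and Lemma \ref{lemma:orth},
\begin{align*}
S_{\xi}\otimes S_{\xi}&\cong\RGc\big(P\times P,\LL(Q(\phi+\eta)-Q(\phi),\xi)\big)\\
&\cong\RGc\big(R,\LL(Q(\eta),\xi)\big)[-2g\delta].
\end{align*}
Since $\Lambda$ is a field, $S_{\xi}$ lies in degrees $\leq g\delta+g\delta_{v}$.

Suppose that $u=h$. Then $0$ is not a slope of $E^{\vee}\otimes V_{\xi}$, so $R$ is connected and $\RGc(R,\Lambda)$ is one-dimensional. The local system $\LL(Q(\eta),\xi)$ is multiplicative on $R$, because $\LL(B(\eta,\eta'),\xi)$ is trivial on $R\times R$. By Lemma \ref{lemma:orth}, the total cohomology of $S_{\xi}$ has dimension at most one. So the perfect group $J$ acts trivially on it.

\smallskip
\noindent\emph{Summing over the strata.}
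Apply Lemma \ref{lemma:fibres} to $P\times\Xi\to\Xi$. By \eqref{eq:circle}, \eqref{eq:Xi} and \eqref{eq:dv}, the stratum $\Xi^{v}$ contributes to $\RGc(\oY(A))$ only in degrees at most
$$g\delta+g\delta_{v}+2d(A)-2d_{v}\leq g\delta+2d(A)+(g-2h+u+1)\delta_{v}.$$
On the other hand, $m(A)=g\delta+2d(A)+(g-h+1)\delta$. Recall that $h\leq g$ and $\delta_{v}\leq\delta$. The strata with $u=h$ therefore contribute in degrees $\leq m(A)$, and they do so with trivial $J$-action. The strata with $u<h$ contribute in degrees $\leq m(A)-\delta$.
\end{proof}

Removing the boundary of $\oY(A)$ costs half of the range.

\begin{lemma}
\label{lemma:boundary}
Let $A$ have rank $h\leq g$ and slopes $\leq 1/2$. Then $H^{i}_{c}(Y(A))=0$ for $i>m(A)$, and $J$ acts trivially on $H^{i}_{c}(Y(A))$ for $i>m(A)-\delta(A)/2$.
\end{lemma}

\begin{proof}
We use induction on $\delta=\delta(A)$, for all $g$ at once. If $\delta=0$, then $Y(A)$ is a locally profinite set and $m(A)=0$, so there is nothing to prove. Let $\delta>0$.

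\smallskip
\noindent\emph{First case: all slopes of $A$ are less than $1/2$.}
We stratify $\oY(A)$ by the generic rank $h'$ of $\phi$, the isomorphism class $A'$ of the saturation of $\phi(A)$ in $E$, and the length $l$ of $A'/\phi(A)$. Let us check that this is a stratification. The conditions $\wedge^{j}\phi=0$ are closed. Where the rank is $h'>0$, the map $\wedge^{h'}\phi$ is a nonzero section of $W=\wedge^{h'}A^{\vee}\otimes\wedge^{h'}E$, and it has exactly $l$ zeros. The multiplication map
$$\mathbb{P}(\OO(l))\times\mathbb{P}(W(-l))\to\mathbb{P}(W)$$
is proper, and its image is the locus of sections with at least $l$ zeros. Over the locus with exactly $l$ zeros it is bijective on geometric points, hence an isomorphism. On this locus we can therefore divide $\wedge^{h'}\phi$ by its divisor of zeros, and the Pl\"ucker embedding shows that the saturations form a subbundle of $E$. Finally we stratify by the Harder--Narasimhan polygon of this subbundle \cite[II.2.19]{FS}. There are finitely many strata, since $l$ is bounded and the slopes of $A'$ lie between the smallest slope of $A$ and $1/2$.

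The open stratum with $h'=h$ and $l=0$ is $Y(A)$. Let $\Sigma$ be any other stratum, and put $\delta'=\delta(A')$. Then
$$\delta-\delta'=\delta(\ker\phi)+2l>0,$$
because every nonzero subbundle of $A$ has slope $<1/2$. Let $T\subset\HH^{0}(A^{\vee}\otimes A')$ be the locally closed subspace of maps whose cokernel is torsion of length $l$. Composition
$$Y(A')\times T\to\Sigma$$
is a $J$-equivariant torsor under the automorphism group of $A'$.

A point of $T$ gives a generically surjective map $A^{\vee}\otimes A\to A^{\vee}\otimes A'$. Its dual is injective, so $\deg^{-}(A^{\vee}\otimes A')\leq d(A)$. Therefore
$$2\deg^{+}(A^{\vee}\otimes A')\leq h'\delta-h\delta'+2d(A).$$
Put $c=2g+1-h-h'$, so that $c\geq 1$. A direct computation gives
$$m(A')+\big(h'\delta-h\delta'+2d(A)\big)-2d(A')=m(A)-c(\delta-\delta').$$
By induction and Lemmas \ref{lemma:fibres} and \ref{lemma:torsor}, $H^{i}_{c}(\Sigma)$ vanishes for $i>m(A)-c(\delta-\delta')$, and it has trivial $J$-action for $i>m(A)-c(\delta-\delta')-\delta'/2$.

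We claim that $(c-\frac12)(\delta-\delta')\geq 1$. This is clear if $c\geq 2$. If $c=1$, then $h'=h=g$ and $\delta-\delta'=2l\geq 2$, so it holds again. It follows that
$$c(\delta-\delta')\geq 1,\qquad c(\delta-\delta')+\delta'/2\geq\delta/2+1.$$
Let $\partial=\oY(A)\setminus Y(A)$. We have shown that $H^{i-1}_{c}(\partial)$ vanishes for $i>m(A)$ and has trivial $J$-action for $i>m(A)-\delta/2$. The result now follows from Lemma \ref{lemma:circle} and the exact sequence
$$H^{i-1}_{c}(\partial)\to H^{i}_{c}(Y(A))\to H^{i}_{c}(\oY(A)).$$

\smallskip
\noindent\emph{Second case: $1/2$ is a slope of $A$.}
Write $A=A_{0}\oplus A_{1}$, where $A_{0}$ is semistable of slope $1/2$ and rank $h_{0}>0$, and $A_{1}$ has slopes $<1/2$. Then $\delta(A_{1})=\delta$ and $2d(A)=2d(A_{1})+h_{0}\delta$. Restriction maps $Y(A)$ to the locally profinite set $Y(A_{0})$. Fix a point $A_{0}\subset E$ of this set. The quotient $E_{1}=A_{0}^{\perp}/A_{0}$ is a semistable symplectic bundle of rank $2(g-h_{0})$, and $A_{0}^{\perp}\cong A_{0}\oplus E_{1}$. So the fibre is the product of $\HH^{0}(A_{1}^{\vee}\otimes A_{0})$ with the space $Y(A_{1})$ formed using $E_{1}$. By the first case, its cohomology with compact support vanishes above degree
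$$h_{0}\delta+(2g-h-h_{0}+1)\delta+2d(A_{1})=m(A)-h_{0}\delta.$$
The same then holds for $Y(A)$, and this implies both statements.
\end{proof}

We can now verify assumption 3. Write $\delta=\delta(b)$. Since $1/2$ is not a slope of $b$, the bundle $A_{b}$ has rank $g$ and the bundle of $b$ is $A_{b}\oplus A_{b}^{\vee}(1)$. Thus
$$2d_{b}=(g+1)\delta+2d(A_{b}).$$
Let $\tM$ be the chart for $\GL_{g}$ attached to $A_{b}$. Taking the step of the filtration with slopes $<1/2$ gives a $J$-invariant map $Y_{b}\to\tM$. This step is Lagrangian, so the rest of the filtration, and the identification of its graded pieces, are determined by duality. Hence the fibre over a point of $\tM$ with underlying bundle $A$ is $Y(A)$. Here $A$ has rank $g$ and slopes $<1/2$, and $\delta(A)=\delta$. By Lemma \ref{lemma:strata}, the locus of such points has dimension at most $d(A_{b})-d(A)$. Since
$$m(A)+2\big(d(A_{b})-d(A)\big)=2d_{b},$$
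Lemmas \ref{lemma:boundary} and \ref{lemma:fibres} show that $J$ acts trivially on $H^{i}_{c}(Y_{b})$ for $i>2d_{b}-\delta/2$. This proves assumption 3, and with it the theorem.
\end{proof}

\section{Borel stability}
\label{section:Borel}

It remains to apply Theorem \ref{theorem:local} to Igusa varieties. We first recall their basic properties from \cite{Oort}, \cite[\S 4.3]{CS} and \cite[\S 1.1]{KS}. Let $\XX$ be as in the introduction, and let $b$ be the corresponding point of $\Bun_{G}$. We normalize signs so that $b$ and $\XX$ have the same slopes. Then $\delta(b)=\delta(\XX)$, and $J_{b}$ is the group of self-quasi-isogenies of $\XX$ which respect the polarization up to a scalar.

The central leaf of $\XX$ is smooth. Over its perfection there is an $\Aut(\XX)$-torsor $\Ig^{b}$, and $\Ig^{b}/K$ is the perfection of $\Ig_{\XX,K}$. The scheme $\Ig^{b}$ also classifies polarized abelian varieties with level $N$ structure up to $p$-power isogeny, together with a quasi-isogeny from the $p$-divisible group to $\XX$. So it depends only on $b$, and it carries an action of $J_{b}$. If $K$ is pro-$p$, then
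\begin{equation}
\label{eq:inv}
H^{i}(\Ig_{\XX,K},\Z/\ell^{n})=H^{i}(\Ig^{b},\Z/\ell^{n})^{K}.
\end{equation}

The link with $\Bun_{G}$ is the following known result.

\begin{theorem}[\cite{Zhang,DHKZ,HL,CHZ}; see also {\cite[\S 3.2]{CSh}}]
\label{theorem:sheaf}
Let $g\geq 2$. There is a complex $\FF$ of $\Z/\ell^{n}$-modules on $\Bun_{G}$ such that, for every $b$ with slopes in $[0,1]$,
\begin{itemize}
\item[(i)] $\FF_{b}\cong R\Gamma(\Ig^{b},\Z/\ell^{n})$ as a complex of representations of $J_{b}$;
\item[(ii)] $i_{b}^{!}\FF$ lies in degrees $\geq d_{b}$.
\end{itemize}
\end{theorem}

The complex $\FF$ is the direct image of the constant sheaf on the Igusa stack. Statement (ii), which reduces to the case $n=1$ by d\'evissage, is dual to Artin vanishing on the partial minimal compactifications of the $\Ig^{b}$, which are affine.

\begin{theorem}
\label{theorem:Borel}
Suppose that $g\geq 2$ and that $1/2$ is not a slope of $\XX$. Let $i<\delta(\XX)/2$.
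\begin{itemize}
\item[(a)] If $K'\subset K$ are open pro-$p$ subgroups of $\Aut(\XX)$ with the same group of multipliers, then
$$H^{i}(\Ig_{\XX,K},\Z/\ell^{n})\to H^{i}(\Ig_{\XX,K'},\Z/\ell^{n})$$
is an isomorphism.
\item[(b)] If $\XX$ is ordinary, then $H^{i}(\Ig_{1},\Z/\ell^{n})\to H^{i}(\Ig_{m},\Z/\ell^{n})$ is an isomorphism for all $m\geq 1$.
\item[(c)] If $i>0$, then $H^{i}(\Ig_{\XX,K},\Q_{\ell})=0$ for every open subgroup $K\subset\Aut(\XX)$.
\end{itemize}
\end{theorem}

\begin{proof}
Write $H=H^{i}(\Ig^{b},\Z/\ell^{n})$. By Theorems \ref{theorem:sheaf} and \ref{theorem:local},
\begin{equation}
\label{eq:global}
(\gamma-1)^{2^{i+1}}H^{K}=0
\end{equation}
whenever $\gamma\in J_{b}^{1}$ normalizes the open pro-$p$ subgroup $K$.

\smallskip
\noindent\emph{Pro-$p$ subgroups of $J_{b}^{1}$ act trivially.}
Let $\gamma$ lie in such a subgroup. Any class in $H$ is fixed by some open pro-$p$ subgroup $K$ normalized by $\gamma$. The order of $\gamma$ on $H^{K}$ is a power of $p$. By \eqref{eq:global} it is also a power of $\ell$. So $\gamma$ acts trivially.

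In the situation of (a) we have $K=(K\cap J_{b}^{1})K'$. Hence $H^{K}=H^{K'}$, and (a) follows from \eqref{eq:inv}.

For (b), put $\Ig_{\infty}=\varprojlim\Ig_{m}$. Over a perfect base, an ordinary $p$-divisible group is the product of its multiplicative and \'etale parts. So an isomorphism with $\XX$ amounts to a trivialization of the multiplicative part and a multiplier. Thus $\Ig^{b}$ is the perfection of $\Z_{p}^{\times}\times\Ig_{\infty}$, with $\GL_{g}(\Z_{p})\subset J_{b}^{1}$ acting on the second factor. It follows that the pro-$p$ group $K_{m}=\ker(\GL_{g}(\Z_{p})\to\GL_{g}(\Z/p^{m}))$ acts trivially on $H^{i}(\Ig_{\infty},\Z/\ell^{n})$ for $m\geq 1$. Its invariants are $H^{i}(\Ig_{m},\Z/\ell^{n})$, which proves (b).

\smallskip
\noindent\emph{Frobenius acts unipotently.}
Pullback along a finite \'etale cover is injective on $\Q_{\ell}$-cohomology, so in proving (c) we may shrink $K$. We may therefore take $K$ to be pro-$p$, and we may replace $\XX$ by an isogenous group. Choose $\XX$ to be a product of isoclinic groups defined over a finite field $\F_{q}$, with $q\equiv 1\pmod N$, such that the $q$-Frobenius endomorphism $\pi$ of $\XX$ is multiplication by $q^{\lambda}$ on the factor of slope $\lambda$. Then $\pi$ is central in $J_{b}$ and has multiplier $q$, and $\Ig^{b}$ and $\Ig_{\XX,K}$ are defined over $\F_{q}$.

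The $q$-Frobenius isogeny identifies an abelian variety with its Frobenius twist, compatibly with level structures. So the $q$-Frobenius of $\Ig^{b}$ is the action of $\pi$, or of $\pi^{-1}$, depending on conventions \cite[\S 1.1, Fact 4]{KS}. The scalar $q\in J_{b}$ acts by multiplying the level $N$ structure by $q^{\pm1}$, that is, trivially. Hence
$$\gamma=\pi^{2}q^{-1}$$
is a central element of $J_{b}$ with multiplier $1$, and $\gamma^{\pm1}$ acts as the $q^{2}$-Frobenius. The exponent in \eqref{eq:global} is independent of $n$. Passing to the limit, we see that the $q^{2}$-Frobenius is unipotent on $H^{i}(\Ig_{\XX,K},\Q_{\ell})$, so this group is pure of weight $0$. But $\Ig_{\XX,K}$ is smooth, so the weights on its $i$th cohomology group are at least $i$ \cite[3.3.5]{Deligne}. For $i>0$ the group must therefore vanish.
\end{proof}

For ordinary $\XX$ we have $\delta(\XX)=g$, and each $\Ig_{m}$ is one of the varieties $\Ig_{\XX,K}$. So Theorem \ref{theorem:Borel} contains both of the stability theorems stated in the introduction.

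\end{document}
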